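# Dependence of exponential decay of correlations on the Gibbs measure for Axiom A and Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether a hyperbolic flow with exponential decay of correlations for one Gibbs measure must have it for all Gibbs measures. The answer is negative for $C^\infty$ Axiom A flows, and for volume preserving Anosov flows of class $C^r$, $r<2$, already in dimension three. In both classes the Gibbs measures with exponential decay can be prescribed to form any weak\* open set. For all remaining Gibbs measures the correlations of some smooth observables violate any super-polynomial bound given in advance. In particular there are Anosov flows which mix exponentially: (a) for every Gibbs measure except the volume; (b) for the volume, but not for the measure of maximal entropy. The main step is a spectral estimate for Ruelle transfer operators in which cancellation is required only on cylinders that are typical for the prescribed measures.

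## 1. Introduction and Results

### 1.1 Introduction

By the work of Sinai, Bowen and Ruelle, every Hölder continuous potential on a basic set determines a Gibbs measure. For a mixing basic set of a diffeomorphism all these measures have exponential decay of correlations [B]. For flows the rate of decay was left open in [BR]. The later results that concern us here fall into three groups.

(a) Dolgopyat [D1] proved exponential decay for all Gibbs measures of geodesic flows on negatively curved surfaces, and Liverani [L] proved it for the volume of contact Anosov flows. Stoyanov treated all Gibbs measures for a class of Axiom A flows [S1], and those Gibbs measures of contact Anosov flows that have a Pesin set with exponentially small tails [S2]. All Gibbs measures are covered by Tsujii and Zhang [TZ] for mixing $C^\infty$ Anosov flows in dimension three, and by Wu [W] for smooth contact Anosov flows. Dolgopyat [D3] showed that generic suspensions of subshifts of finite type mix exponentially, and Field [F] gave smooth examples.

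(b) Ruelle [R] and Pollicott [P] found mixing Axiom A flows without exponential decay. Their roof functions are locally constant, and this rules out exponential decay for all Gibbs measures at once.

(c) Dolgopyat [D2] gave necessary and sufficient conditions for rapid mixing, that is, for super-polynomial decay on smooth observables. These conditions do not involve the measure, so rapid mixing is a property of the flow alone. It holds on an open and dense set of Axiom A flows [FMT].

This leads to the question whether exponential mixing is also a property of the flow alone. A positive answer would reduce the study of all Gibbs measures to that of a single convenient one. **We show that the answer is negative, and that no rate faster than rapid mixing passes from one Gibbs measure to another.**

### 1.2 Statement of results

Let $T$ be a $C^\infty$ diffeomorphism of a compact manifold $X$, let $\Lambda$ be a basic set of $T$, and let $\tau_*:X\to(0,\infty)$ be $C^\infty$. We consider two cases.

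**(I)** $T$ satisfies Axiom A, $\Lambda$ is a topologically mixing Cantor set, $\tau_*$ is locally constant on $\Lambda$, and $r=\infty$. Smale's horseshoe in $S^2$ with $\tau_*=1$ is an example.

**(II)** $X=\Lambda=\mathbb T^2$, $T=\begin{pmatrix}2&1\\1&1\end{pmatrix}$, $\tau_*$ is arbitrary, and $1<r<2$.

For a positive $\tau\in C^r(X)$ let $\phi_t$ be the suspension flow with roof $\tau$. We regard it as a $C^r$ time change of the suspension with roof $1$, with unchanged speed in a flow box $X\times[0,s_0]$. It is an Axiom A flow in case (I) and a volume preserving Anosov flow in case (II). Its Gibbs measures on the basic set over $\Lambda$ are exactly the measures $\mu^\tau=(\mu\times ds)/\mu(\tau)$, where $\mu$ is a Gibbs measure of $T$ on $\Lambda$ (see [BR]). Set
$$\rho_{A,B}(t)=\int A\cdot B\circ\phi_t\,d\mu^\tau-\int A\,d\mu^\tau\int B\,d\mu^\tau .$$
We call $\mu^\tau$ *exponentially mixing* if for every $\alpha\in(0,1]$ there are $C,c>0$ such that $|\rho_{A,B}(t)|\le Ce^{-ct}\|A\|_\alpha\|B\|_\alpha$ for all $t\ge0$ and all $\alpha$-Hölder $A,B$.

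Let $\mathcal P(\Lambda)$ be the space of Borel probability measures on $\Lambda$ with the weak\* topology. Our main theorem reads as follows.

**Theorem 1.1.** *Assume (I) or (II). Let $\mathcal U\subset\mathcal P(\Lambda)$ be open, and let $\kappa:[1,\infty)\to(0,\infty)$ satisfy $\kappa(t)=O(t^{-p})$ for every $p$. There exist roof functions $\tau\in C^r(X)$, arbitrarily $C^r$-close to $\tau_*$, such that for every Gibbs measure $\mu$ on $\Lambda$:*

(a) *if $\mu\in\mathcal U$, then $\mu^\tau$ is exponentially mixing;*

(b) *if $\mu\notin\mathcal U$, then $\mu^\tau$ is not exponentially mixing, and there are $C^\infty$ functions $A,B$ with $\limsup_{t\to\infty}|\rho_{A,B}(t)|/\kappa(t)=\infty$.*

If $\mathcal U$ contains a Gibbs measure, then all Gibbs measures mix rapidly by [D2]. So the assumption on $\kappa$ cannot be weakened.

**Corollary 1.2.** *Let $1<r<2$. On compact three-manifolds there exist:*

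(a) *a $C^\infty$ Axiom A flow with a basic set on which all Gibbs measures except exactly one are exponentially mixing;*

(b) *a volume preserving $C^r$ Anosov flow which is exponentially mixing for the measure of maximal entropy, and for which the volume is the only Gibbs measure that is not exponentially mixing;*

(c) *a volume preserving $C^r$ Anosov flow which is exponentially mixing for the volume but not for the measure of maximal entropy.*

By [TZ], parts (b) and (c) are false for $r=\infty$. We do not treat Anosov flows with $2\le r<\infty$.

Theorem 1.1(a) comes from a spectral estimate. Code $\Lambda$ by a subshift $(\Sigma,\sigma)$ as in Sect. 2. Let $\tau^+$ be the function of the future coordinates cohomologous to $\tau$, and let $\mathcal F_\theta^+$ be the usual space of Lipschitz functions on the one-sided shift. The Ruelle operator of a function $g$ is $L_gh(x)=\sum_{\sigma y=x}e^{g(y)}h(y)$.

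**Theorem 1.3.** *The roof function in Theorem 1.1 can be chosen with the following property. Let $\mu\in\mathcal U$ be a Gibbs measure with normalized one-sided potential $f$, and let $\theta<1$ be sufficiently close to $1$. Then there are $a_0,b_*,C,c>0$ such that on $\mathcal F^+_\theta$*
$$\|L^j_{f-(a+ib)\tau^+}\|_\theta\le|b|^Ce^{-cj},\qquad |a|\le a_0,\ |b|\ge b_*,\ j\ge0. \tag{1.1}$$

### 1.3 Plan of the work and comments on the proofs

Sect. 2 fixes the notation and states some auxiliary facts, which are proved in the Appendix.

The roof function is built in stages in Sect. 3. At stage $k$ we first round the roof, modulo a coboundary, to a fine lattice $\epsilon_k\mathbb Z$. We then add independent random constants on those cylinders whose empirical measures lie in $\mathcal U$. A measure outside $\mathcal U$ gives these cylinders very little mass, so its flow has an approximate eigenfunction of frequency $2\pi/\epsilon_k$ (Sect. 6). This is the mechanism of [R] and [P].

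For a measure in $\mathcal U$ the same cylinders carry all but exponentially little mass, and the random constants produce cancellation there (Sect. 4). That cancellation is needed only outside a set of exponentially small measure is a device of [S2]. The use of a norm depending on the frequency in Sect. 5 is due to Dolgopyat [D1]. Random perturbations of roof functions were used for a different purpose by Gossart [G].

One roof function has to serve uncountably many measures. For this reason the probability of failure in Sect. 4 is made doubly exponentially small, which allows a union bound over a whole ball of potentials. The results are put together in Sect. 7.

## 2. Preliminaries

Let $\pi:\Sigma\to\Lambda$ be a Hölder coding by a mixing two-sided subshift of finite type. In case (I) we use a fine partition of $\Lambda$ into open and closed sets, so that $\pi$ is a homeomorphism. In case (II) we use a Markov partition into small rectangles with sides along the eigendirections [AW], and $\lambda>1$ denotes the larger eigenvalue. Every Gibbs measure on $\Lambda$ lifts to an isomorphic Gibbs measure on $\Sigma$ (see [B]). Functions and measures keep their names when lifted. The letters $C,c$ denote positive constants which may change from line to line.

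An *$n$-cylinder* is a non-empty set obtained by prescribing $x_{-n},\dots,x_n$. We identify it with the prescribed word. Let $W_n$ be the set of all $n$-cylinders, and fix a point $x_v$ in each $v\in W_n$. Let $\operatorname{var}_ng$ be the largest oscillation of $g$ on an $n$-cylinder, and set
$$\|g\|_\theta=\|g\|_\infty+\sup_n\theta^{-n}\operatorname{var}_ng .$$
The functions with finite norm form the space $\mathcal F_\theta$. Those depending only on $x_0,x_1,\dots$ form $\mathcal F_\theta^+$. We write $S_Ng=\sum_{i=0}^{N-1}g\circ\sigma^i$.

We recall Sinai's lemma (see [PP]). Let $\hat x$ have the same coordinates as $x$ for $i\ge0$, and a past depending only on $x_0$. Set
$$u_g(x)=\sum_{i\ge0}\big[g(\sigma^ix)-g(\sigma^i\hat x)\big],\qquad g^+=g+u_g\circ\sigma-u_g .$$
Then $g^+$ depends only on $x_0,x_1,\dots$. Splitting the series at $i=j/2$ gives
$$\operatorname{var}_ju_g+\operatorname{var}_jg^+\le C\sum_{i\ge(j-1)/2}\operatorname{var}_ig . \tag{2.1}$$

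Fix real functions $g_1,g_2,\dots$ on $\Lambda$, bounded by $1$ and $1$-Lipschitz, whose span is dense in $C(\Lambda)$. The metric $\operatorname{dist}(\nu,\nu')=\sum_j2^{-j}|\nu(g_j)-\nu'(g_j)|$ defines the weak\* topology. Let $e_n(x)$ be the average of the Dirac masses at $T^i\pi x$, $|i|\le n$. If $x,y$ lie in the same $n$-cylinder, then $\operatorname{dist}(e_n(x),e_n(y))\le C/n$.

**Lemma 2.1.** *For every Gibbs measure $\mu$ there are $C,c>0$ such that*
$$\mu\{x:\operatorname{dist}(e_n(x),\mu)\ge\delta\}\le C\delta^{-1}e^{-c\delta^2n},\qquad n\ge1,\ 0<\delta\le1 .$$

**Fix a constant** $\gamma>0$. In case (I) take $\gamma=1$. In case (II) take $\gamma$ so small that
$$(\lambda e^\gamma)^r<\lambda^2e^{-4\gamma}; \tag{2.2}$$
in particular $e^{5\gamma}<\lambda$.

**Lemma 2.2.** *For large $n$ there are $C^\infty$ functions $\chi_v:X\to[0,1]$ $(v\in W_n)$ with disjoint supports, and a union $Z_n$ of $2n$-cylinders, such that:*

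(a) *on $\Sigma$ we have $\chi_v=0$ outside $v$ and $\chi_v=1$ on $v\setminus Z_n$;*

(b) *for every Gibbs measure $\mu$ there are $C,c>0$ with $\mu(Z_n)\le Ce^{-cn}$;*

(c) *$\|\chi_v\|_{C^q}\le C_qK^{qn}$ for all integers $q\ge0$, where $K$ is a constant, and $K=\lambda e^\gamma$ in case (II).*

**Lemma 2.3.** *In case (II), for $g\in C^2(X)$ and $n\ge1$ set $U=u_g-\sum_{i=1}^ng^+\circ\sigma^{-i}$. Then*
$$\operatorname{var}_n(g+U\circ\sigma-U)\le Cn\lambda^{-2n}\|g\|_{C^2},\qquad\operatorname{var}_jU\le Cn\lambda^{-(j-n)/2}\|g\|_{C^2}\quad(j\ge n).$$

The next statement is due to Pollicott [P] and Dolgopyat [D1].

**Lemma 2.4.** *If (1.1) holds for all $\theta$ sufficiently close to $1$, then $\mu^\tau$ is exponentially mixing.*

## 3. Construction of the roof function

### 3.1 Choice of constants and cylinders

Replacing $\kappa$ by a larger function, we may assume that $\kappa(t)\ge e^{-\sqrt t}$. Set $n_k=12^k$. **Fix a non-increasing sequence** $\delta_k\in(0,1]$ tending to $0$ so slowly that for all large $k$
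$$\delta_k\ge n_k^{-1/6},\qquad\sup_{t\ge T_k}\kappa(t)\le e^{-n_k/\delta_k^2},\quad\text{where }T_k=e^{\delta_k^3n_k}. \tag{3.1}$$
This is possible because, with $\delta_k$ replaced by any fixed $\delta>0$, both inequalities hold for large $k$. Set
$$d_k=\begin{cases}e^{-n_k/\delta_k}&\text{in case (I)},\\ \lambda^{-2n_k}e^{4\gamma n_k}&\text{in case (II)},\end{cases}\qquad\epsilon_k=d_ke^{-2\gamma n_k},\qquad b_k=\frac{e^{\gamma n_k}}{d_k}.$$
In both cases $b_k$ increases to infinity, and
$$d_{k+1}\le d_k^{12}\le\epsilon_ke^{-\gamma n_k},\qquad e^{\gamma n_k}\le b_k\le\epsilon_k^{-1}\le e^{Cn_k/\delta_k}. \tag{3.2}$$

Call $v\in W_{n_k}$ *active* if the open ball with centre $e_{n_k}(x_v)$ and radius $\delta_k$ lies in $\mathcal U$. Let $\mathcal A_k$ be the set of active cylinders and $H_k$ their union. Set
$$G_k=H_k\setminus Z_{n_k}.$$
This is a union of $2n_k$-cylinders.

**Lemma 3.1.** *Let $\mu$ be a Gibbs measure. There are $C,c>0$ such that for large $k$:*

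(a) *$\mu(\Sigma\setminus G_k)\le Ce^{-cn_k}$ if $\mu\in\mathcal U$;*

(b) *$\mu(H_k\cup Z_{n_k})\le C\delta_k^{-1}e^{-c\delta_k^2n_k}$ if $\mu\notin\mathcal U$.*

*Proof.* (a) Some ball about $\mu$ of radius $2\delta\le1$ lies in $\mathcal U$. For large $k$, every $x\notin H_k$ then has $\operatorname{dist}(e_{n_k}(x),\mu)\ge\delta$.

(b) Every $x\in H_k$ has $\operatorname{dist}(e_{n_k}(x),\mu)\ge\delta_k-C/n_k\ge\delta_k/2$.

In both cases it remains to apply Lemmas 2.1 and 2.2(b). ∎

### 3.2 Definition of the roof function

Let $k_0$ be large. For $k\ge k_0$ and $v\in\mathcal A_k$ let $\omega_v$ be uniformly distributed in $[0,d_k]$, all these variables being independent. Starting from $\tau_{k_0-1}=\tau_*$, we define $C^\infty$ functions
$$\tau_k=\tau_{k-1}+\sum_{v\in W_{n_k}}y_v\chi_v+\sum_{v\in\mathcal A_k}\omega_v\chi_v .$$

The numbers $y_v$ are chosen as follows. In case (I) set $U_k=0$. In case (II) let $U_k$ be the function from Lemma 2.3 with $g=\tau_{k-1}$ and $n=n_k$. Let $y_v\in[0,\epsilon_k)$ be determined by
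$$(\tau_{k-1}+U_k\circ\sigma-U_k)(x_v)+y_v\in\epsilon_k\mathbb Z .$$
**The numbers $y_v$ of stage $k$ depend only on the random variables of the earlier stages.**

Since the supports of the $\chi_v$ are disjoint, $\|\tau_k-\tau_{k-1}\|_{C^q}\le C_qd_kK^{qn_k}$. By interpolation this also holds for non-integer $q$. In case (I) these bounds are summable for every $q$, because $\delta_k\to0$. In case (II) they are summable for $q=r$, by (2.2). Hence
$$\tau=\lim_{k\to\infty}\tau_k$$
exists in $C^r(X)$. For large $k_0$ it is positive and as close to $\tau_*$ as we wish, whatever the values of the $\omega_v$. By (3.2),
$$\|\tau-\tau_k\|_\infty\le Cd_{k+1}\le C\epsilon_ke^{-\gamma n_k}. \tag{3.3}$$

**Lemma 3.2.** *There are $\theta_0\in(0,1)$, an integer $C_0\geq1$ and $C>0$ such that for all values of the $\omega_v$ and all large $k$:*

(a) *outside $H_k\cup Z_{n_k}$ the function $\tau+U_k\circ\sigma-U_k$ is within $C\epsilon_ke^{-\gamma n_k}$ of $\epsilon_k\mathbb Z$;*

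(b) *$b_{k+1}(\operatorname{var}_j\tau+\operatorname{var}_j\tau^+)\le\theta_0^j$ for all $j\ge C_0n_k$.*

*Proof.* (a) By (3.3) and the choice of $y_v$, it is enough to show that
$$\operatorname{var}_{n_k}(\tau_{k-1}+U_k\circ\sigma-U_k)\le C\epsilon_ke^{-\gamma n_k}.$$
In case (I) the left side is zero. In case (II) we have $\|\tau_l-\tau_{l-1}\|_{C^2}\le Ce^{6\gamma n_l}$, and so
$$\|\tau_{k-1}\|_{C^2}\le Ce^{\gamma n_k/2}. \tag{3.4}$$
Since $\epsilon_ke^{-\gamma n_k}=\lambda^{-2n_k}e^{\gamma n_k}$, the claim follows from Lemma 2.3.

(b) In case (II), $\tau$ is Lipschitz, so $\operatorname{var}_j\tau\le C\lambda^{-j}$, while $b_{k+1}\le\lambda^{24n_k}$.

In case (I), let $j\ge n_{k+1}$. Only the stages $l$ with $n_l>j$ contribute to $\operatorname{var}_j\tau$, each at most $2d_l$. For these $l\ge k+2$, so $b_{k+1}d_l\le e^{-n_l/2}$. Thus $b_{k+1}\operatorname{var}_j\tau\le Ce^{-j/2}$.

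In both cases (2.1) now gives the assertion. ∎

## 4. The main cancellation estimate

In this section $n=n_k$ and $m=C_0n$. We call $[-2n,2n]$ the *window*. For $z\in\Sigma$ and $w\in W_{2n}$ let $z^w$ be the sequence obtained from $z$ by writing $w$ in the window. Sums over $w$ run over the words with $z^w\in\Sigma$. For a Hölder function $g$ and a real Hölder function $\psi$ set
$$\Phi_g(z,w)=\sum_{i\in\mathbb Z}\big[g(\sigma^iz^w)-g(\sigma^iz)\big],\qquad p_{\psi,z}(w)=\frac{e^{\Phi_\psi(z,w)}}{\sum_{w'}e^{\Phi_\psi(z,w')}} .$$
Coboundaries telescope in the first sum, so $\Phi_{\tau^+}=\Phi_\tau$.

**Lemma 4.1.** *Almost surely the following holds. For all $\theta\in(0,1)$ and $Q>0$ there are $c>0$ and $k_1$ such that*
$$\Big|\sum_wp_{\psi,z}(w)e^{-ib\Phi_\tau(z,w)}\Big|\le p_{\psi,z}\{w:w\not\subset G_k\}+e^{-cn_k} \tag{4.1}$$
*whenever $k\ge k_1$, $b_k\le|b|\le b_{k+1}$, $z\in\Sigma$, and $\psi$ is real with $\|\psi\|_\theta\le Q$.*

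*Proof.* Countably many pairs $(\theta,Q)$ suffice, so we fix one. The constants below depend on it, but not on $k,b,z,\psi$ or the $\omega_v$. Write $p=p_{\psi,z}$.

*Step 1: prescribed words are unlikely.* Choose $M$ so that any two symbols can be joined by at least two different intermediate words of length $M$. Changing $w$ in a block of length $M$ changes $\Phi_\psi(z,w)$ by a bounded amount. So, given all other symbols, each value of such a block has conditional probability at most $1-c$. Using disjoint blocks we find $c_1>0$ such that
$$p\{w\text{ has prescribed symbols at }n\text{ given consecutive places}\}\le Ce^{-c_1n}. \tag{4.2}$$

*Step 2: reduction to finitely many sums.* By Lemma 3.2(b), the terms with $|i|>2n+m$ contribute $O(\theta_0^m)$ to $b\Phi_\tau(z,w)$. The terms $\tau(\sigma^iz)$ do not depend on $w$. Hence, up to $O(e^{-cn})$, the left side of (4.1) is the modulus of
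$$\sum_wp(w)\exp\Big(-ib\sum_{|l|\le2n+m}\tau(\sigma^lz^w)\Big). \tag{4.3}$$

Let $c_2>0$. Each of the following operations changes both (4.3) and $p\{w\not\subset G_k\}$ by an exponentially small amount:

- changing $z$ outside $[-2n-2m,2n+2m]$, by Lemma 3.2(b) and $\|\psi\|_\theta\le Q$;
- changing $b$ by at most $e^{-n}$, since $\tau$ is bounded;
- replacing $\psi$ by $\psi'$ with $\|\psi'\|_\theta\le Q$ and $\|\psi-\psi'\|_\infty\le e^{-c_2n}$, since then $|\Phi_\psi-\Phi_{\psi'}|\le Cne^{-c_2n}+C\theta^n$.

A function with $\|\psi\|_\theta\le Q$ is determined to within $\eta$ by its approximate values at the points $x_v$, $v\in W_j$, where $j=O(\log(1/\eta))$. So for small $\eta$ this ball contains an $\eta$-net in the uniform norm with at most $\exp(\eta^{-C})$ elements. Fix $c_2$ so small that for $\eta=e^{-c_2n}$ this number is at most $\exp(e^{c_1n/4})$.

By (3.1) and (3.2), $b_{k+1}\le e^{n^2}$ for large $k$. It is therefore enough to consider a non-random set of at most
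$$\exp\big(n^3+e^{c_1n/4}\big) \tag{4.4}$$
triples $(z,b,\psi)$.

*Step 3: removal of the dependent terms.* Set
$$\tilde\tau=\tau_k+\sum_{v\in\mathcal A_{k+1}}\omega_v\chi_v .$$
By (3.3), $\|\tau-\tilde\tau\|_\infty\le C\epsilon_{k+1}$. Also $|b|\epsilon_{k+1}\le e^{-\gamma n_{k+1}}$. So we may replace $\tau$ by $\tilde\tau$ in (4.3), with an exponentially small error. Call the resulting sum $S$. The function $\tilde\tau$ depends on the variables of stage $k$ only through the term $\sum_{v\in\mathcal A_k}\omega_v\chi_v$.

*Step 4: the mean of $S$.* Fix one of the triples. Let $\mathcal V$ be the set of those $v=(v_{-n},\dots,v_n)\in W_n$ such that, for some $l$ with $2n<l\le2n+m$,
$$(v_0,\dots,v_n)=(z_l,\dots,z_{l+n})\quad\text{or}\quad(v_{-n},\dots,v_0)=(z_{-l-n},\dots,z_{-l}).$$
For $2n<|l|\le2n+m$ and every $w$, the $n$-cylinder containing $\sigma^lz^w$ belongs to $\mathcal V$.

Condition on all random variables except the $\omega_v$ with $v\in\mathcal A_k\setminus\mathcal V$. Then
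$$S=\sum_wp(w)\,\eta(w)\prod_{v\in\mathcal A_k\setminus\mathcal V}e^{-ib\,\omega_vN_v(w)},\qquad N_v(w)=\sum_{|l|\le2n}\chi_v(\sigma^lz^w)\ge0,$$
where the $\eta(w)$ are fixed numbers of modulus one.

Let $v(w)$ be the $n$-cylinder containing $w$. By (4.2), $p\{v(w)\in\mathcal V\}\le Cne^{-c_1n}$. If $w\subset G_k$ and $v=v(w)\notin\mathcal V$, then $v\in\mathcal A_k\setminus\mathcal V$ and $N_v(w)\ge1$. In that case
$$\big|\mathbb E\,e^{-ib\,\omega_vN_v(w)}\big|\le\frac2{|b|d_k}\le2e^{-\gamma n}.$$
By independence,
$$|\mathbb ES|\le p\{w\not\subset G_k\}+Cne^{-c_1n}+2e^{-\gamma n}. \tag{4.5}$$

*Step 5: concentration.* Changing a single $\omega_v$ changes $S$ by at most
$$\Delta_v=2\sum_{|l|\le2n}p\{w:\sigma^lz^w\in v\}.$$
Clearly $\sum_v\Delta_v\le2(4n+1)$. For $|l|\le2n$ the condition $\sigma^lz^w\in v$ prescribes at least $n$ consecutive symbols in the window. So $\Delta_v\le Cne^{-c_1n}$ by (4.2), and $\sum_v\Delta_v^2\le Cn^2e^{-c_1n}$.

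The bounded differences inequality [M], applied to the real and imaginary parts of $S$, states that
$$\mathbb P\{|S-\mathbb ES|\ge t\}\le4\exp\Big(-t^2\Big/\sum_v\Delta_v^2\Big).$$
For $t=e^{-c_1n/8}$ and large $k$ the right side is at most $4\exp(-e^{c_1n/2})$. Its product with (4.4) is summable in $k$. The Borel–Cantelli lemma and (4.5) now give (4.1). ∎

**From now on we fix values of the $\omega_v$ for which the conclusion of Lemma 4.1 holds.** This choice does not depend on any Gibbs measure.

## 5. Contraction estimates

*Proof of Theorem 1.3.* Let $\mu\in\mathcal U$, so that $L_f1=1$ for its potential $f$. Let $\theta\in[\theta_0,1)$ be such that $f,\tau^+\in\mathcal F_\theta^+$. For $|a|\le1$ and large $|b|$ set
$$\psi=f-a\tau^+,\qquad F=\psi-ib\tau^+,\qquad L=L_F .$$
The norms $\|\psi\|_\theta$ are bounded, and $L_\psi^N1\le e^{C|a|N}$ for all $N$.

Choose $k$ with $b_k\le|b|\le b_{k+1}$, and set $n=n_k$, $m=C_0n$. By Lemma 3.2(b),
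$$\operatorname{var}_jF\le C\theta^j,\qquad j\ge m. \tag{5.1}$$
We use the norm
$$\|h\|'=\max\Big\{\|h\|_\infty,\ \sup_{j\ge m}\theta^{m-j}\operatorname{var}_jh\Big\}.$$
It satisfies $\|h\|'\le\|h\|_\theta\le3\theta^{-m}\|h\|'$.

Let $\|h\|'\le1$, $N\ge0$ and $j\ge m$. Pairing the preimages that begin with the same word and using (5.1), we get the Lasota–Yorke inequality
$$\theta^{m-j}\operatorname{var}_j(L^Nh)\le Ce^{C|a|N}\theta^{m-j}\big(\operatorname{var}_{N+j}h+\theta^j\big)\le Ce^{C|a|N}(\theta^N+\theta^m). \tag{5.2}$$
In particular $\|L^N\|'\le Ce^{C|a|N}$ for every $N$.

Now take $N=(2m+1)+(4n+1)$. Then
$$L^Nh(x)=\sum_{u}\sum_we^{S_NF(uwx)}h(uwx),$$
where $u$ and $w$ have lengths $2m+1$ and $4n+1$, and $uwx$ is admissible.

Fix $x$, $u$ and one such word $w_0$. Extend $uw_0x$ to a two-sided sequence $z$, indexed so that $w_0$ occupies the window. Then $|h(uwx)-h(uw_0x)|\le\theta^m$. Since $F$ depends only on the future coordinates, (5.1) gives
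$$S_NF(uwx)-S_NF(uw_0x)=\Phi_\psi(z,w)-ib\Phi_\tau(z,w)+O(\theta^m).$$
Thus, by Lemma 4.1,
$$\Big|\sum_we^{S_NF(uwx)}h(uwx)\Big|\le C\big(p_{\psi,z}\{w\not\subset G_k\}+e^{-cn}\big)\sum_we^{S_N\psi(uwx)} .$$

Since $|\Phi_\psi-\Phi_f|\le C|a|n$, the Gibbs property of $\mu$ gives
$$p_{\psi,z}(w)\le e^{C|a|n}p_{f,z}(w)\le Ce^{C|a|n}\mu(w).$$
By Lemma 3.1(a), it follows that $p_{\psi,z}\{w\not\subset G_k\}\le Ce^{C|a|n-cn}$. Summing over $u$ and using (5.2), we obtain
$$\|L^N\|'\le Ce^{C|a|N-cN}.$$

The constants here do not depend on $a$ or $b$. So there are $a_0,c'>0$ with $\|L^N\|'\le e^{-c'N}$ for $|a|\le a_0$ and large $|b|$. Dividing any $j\ge0$ by $N$ with remainder and returning to the norm $\|\cdot\|_\theta$, we get $\|L^j\|_\theta\le e^{Cn}e^{-c'j}$. Finally $e^{\gamma n}\le b_k\le|b|$, which proves (1.1). ∎

## 6. Lower bounds for correlations

Fix a non-zero $C^\infty$ function $\zeta:\mathbb R\to[0,1]$ supported in a compact interval $I\subset(0,s_0)$. We also regard $\zeta(s)$ as a function on the suspension. Let $\mathcal E$ be the Fréchet space of complex $C^\infty$ functions supported in $X\times I$.

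**Lemma 6.1.** *Let $\mu\notin\mathcal U$ be a Gibbs measure. There is $c_3>0$ such that for every large $k$ one can find $A_k\in\mathcal E$ and $t_k\in[T_k,2T_k]$ with*
$$|\rho_{\bar A_k,A_k}(t_k)|\ge c_3,\qquad\|A_k\|_{C^q}\le e^{C_qn_k/\delta_k}\quad(q\ge0).$$

*Proof.* Set $\xi=2\pi/\epsilon_k$ and $U=U_k$. By Lemmas 3.2(a) and 3.1(b),
$$\beta_k:=\int\big|e^{i\xi(\tau+U\circ\sigma-U)}-1\big|\,d\mu\le C\delta_k^{-1}e^{-c\delta_k^2n_k}.$$
Since $\delta_k\to0$, (3.1) gives $T_k\to\infty$ and $T_k\beta_k\to0$.

For $x\in\Sigma$ and $0\le s<\tau(x)$ set $E(x,s)=e^{i\xi(s-U(x))}$. If $\phi_t(x,s)$ lies over $\sigma^Nx$, then $N\le C(1+t)$ and
$$E(\phi_t(x,s))=e^{i\xi t}E(x,s)\,e^{-i\xi S_N(\tau+U\circ\sigma-U)(x)} .$$
By the invariance of $\mu$,
$$\int\big|E\circ\phi_t-e^{i\xi t}E\big|\,d\mu^\tau\le CT_k\beta_k\to0,\qquad0\le t\le2T_k. \tag{6.1}$$

Next we replace $\zeta E$ by a smooth function. Let $j=\lceil C'n_k/\delta_k\rceil$. By Lemma 2.3, (3.2) and (3.4), $\xi\operatorname{var}_jU\to0$ if the constant $C'$ is large enough. Set
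$$A_k(x,s)=\zeta(s)e^{i\xi s}\sum_{v\in W_j}\chi_v(x)e^{-i\xi U(x_v)} .$$
The bound on $\|A_k\|_{C^q}$ follows from Lemma 2.2(c) and (3.2). Moreover $|A_k|\le1$, and $A_k-\zeta E\to0$ in $L^1(\mu^\tau)$ because $\mu(Z_j)\to0$.

Integration by parts in $s$ gives $\int\zeta E\,d\mu^\tau=O(1/\xi)$. Together with (6.1), this yields
$$\rho_{\bar A_k,A_k}(t)=e^{i\xi t}\int\zeta\cdot\zeta\circ\phi_t\,d\mu^\tau+o(1)$$
uniformly for $0\le t\le2T_k$. By ergodicity, the average of the last integral over $[T_k,2T_k]$ tends to $(\int\zeta\,d\mu^\tau)^2>0$. This provides $t_k$. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.1.* Part (a) follows from Theorem 1.3 and Lemma 2.4.

Let $\mu\notin\mathcal U$, and take $A_k$, $t_k$ from Lemma 6.1. Suppose that $\sup_k|\rho_{A,B}(t_k)|/\kappa(t_k)$ is finite for all $A,B\in\mathcal E$. By Baire's theorem this supremum is bounded on a non-empty open subset of $\mathcal E\times\mathcal E$. By bilinearity there are then $C$ and $q$ with
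$$|\rho_{A,B}(t_k)|\le C\kappa(t_k)\|A\|_{C^q}\|B\|_{C^q}$$
for all $A,B\in\mathcal E$ and all $k$. Lemma 6.1 and (3.1) give
$$c_3\le C\exp\big(-n_k/\delta_k^2+2C_qn_k/\delta_k\big)\to0,$$
a contradiction. So the upper limit in (b) is infinite for some $A,B\in\mathcal E$. Since $\kappa(t)\ge e^{-\sqrt t}$, the measure $\mu^\tau$ is not exponentially mixing. ∎

*Proof of Corollary 1.2.* For (a) use the horseshoe in $S^2$, and let $\mathcal U$ be the complement of one Gibbs measure.

For (b) and (c) use case (II) with $\tau_*(x)=2+\cos2\pi x_1$. The volume corresponds to the Lebesgue measure $\ell$ on $\mathbb T^2$. The measure of maximal entropy corresponds to the unique invariant measure $\mu_\tau$ maximizing $h_\mu(T)/\mu(\tau)$. This is the Gibbs measure of $-h\tau$, where $h>0$ is the topological entropy of the flow.

We have $\tau_*(0)=3$ and $\ell(\tau_*)=2$, so $\tau_*$ is not cohomologous to a constant. Hence $\mu_{\tau_*}\ne\ell$. Choose disjoint open neighbourhoods $\mathcal U_1$ of $\ell$ and $\mathcal U_2$ of $\mu_{\tau_*}$. By uniqueness and the upper semicontinuity of entropy, $\mu_\tau\in\mathcal U_2$ whenever $\tau$ is uniformly close to $\tau_*$. Now apply Theorem 1.1 with $\mathcal U=\mathcal P(\Lambda)\setminus\{\ell\}$ for (b), and with $\mathcal U=\mathcal U_1$ for (c). ∎

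## 8. Appendix: Proofs of the lemmas in Sect. 2

*Proof of Lemma 2.1.* The pressure $P$ is analytic on $\mathcal F_\theta$, and its derivative at the potential $f$ of $\mu$ is $\mu$ (see [PP]). The $g_j$ form a bounded set in $\mathcal F_\theta$ for some $\theta$. Hence, by the Gibbs property, for small $|s|$ and uniformly in $j$ and $N$,
$$\int e^{s(S_Ng_j-N\mu(g_j))}d\mu\le Ce^{N(P(f+sg_j)-P(f)-s\mu(g_j))}\le Ce^{CNs^2}.$$
If $\operatorname{dist}(e_n(x),\mu)\ge\delta$, then $|e_n(x)(g_j)-\mu(g_j)|\ge\delta/2$ for some $j\le1+\log_2(4/\delta)$. Apply Markov's inequality with $N=2n+1$ and $s=\pm c\delta$. ∎

*Proof of Lemma 2.2.* In case (I) the images of distinct $0$-cylinders are disjoint compact sets, and $T^{\pm1}$ are Lipschitz. So the images of distinct $n$-cylinders are at distance at least $K^{-n}$, for some $K>1$. Let $\chi_v$ be a smooth cut-off equal to $1$ on $\pi(v)$ and supported within $K^{-n}/3$ of it, and let $Z_n=\emptyset$.

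In case (II) the sets $\pi(v)$ are rectangles with disjoint interiors and sides comparable to $\lambda^{-n}$. Let $\chi_v$ be a cut-off supported in the interior of $\pi(v)$ and equal to $1$ at distance at least $\lambda^{-n}e^{-\gamma n}$ from its boundary.

Suppose that $x\in v$ and $\pi x$ is closer than this to a stable side. Then $T^n\pi x$ is within $e^{-\gamma n}$ of a stable side of the Markov rectangle with index $x_n$. The words $(x_n,\dots,x_{n+j})$ cut this rectangle into strips of width at least $c\lambda^{-j}$. For $j=\lfloor\gamma n/\log\lambda-C\rfloor\le n$, the word must therefore be that of one of the two extreme strips. The same applies to the unstable sides and the words $(x_{-n-j},\dots,x_{-n})$.

Let $Z_n$ be the set of those $x$ for which one of these two words is extreme. There are boundedly many extreme words, and each has Gibbs measure at most $Ce^{-cj}$. ∎

*Proof of Lemma 2.3.* We have $g+U\circ\sigma-U=g^+\circ\sigma^{-n}$ and
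$$g^+(x)=g(\hat x)+\sum_{i\ge0}\big[g(\sigma^i(\sigma\hat x))-g(\sigma^i(\widehat{\sigma x}))\big].$$
Let $x_l=y_l$ for $0\le l\le2n$. The images under $\pi$ of $\sigma\hat x$, $\widehat{\sigma x}$, $\sigma\hat y$, $\widehat{\sigma y}$ are the corners of a rectangle with stable side $O(1)$ and unstable side $O(\lambda^{-2n})$. Its image under $T^i$ has area $O(\lambda^{-2n})$ and stable side $O(\lambda^{-i})$.

The alternating sum of $g$ over the corners of this image is therefore at most $C\|g\|_{C^2}\min\{\lambda^{-2n},\lambda^{-i}\}$. Summing over $i$ gives $|g^+(x)-g^+(y)|\le Cn\lambda^{-2n}\|g\|_{C^2}$, which is the first inequality. The second follows from (2.1). ∎

*Proof of Lemma 2.4.* Assume that $\int A\,d\mu^\tau=0$ and $\|A\|_\alpha,\|B\|_\alpha\le1$, and write $\rho=\rho_{A,B}$. For $\operatorname{Re}s>0$ the Laplace transform of $\rho$ is
$$\hat\rho(s)=J(s)+\frac1{\mu(\tau)}\sum_{N\ge0}\int e^{-sS_N\tau^+}A'\cdot B'\circ\sigma^N\,d\mu .$$
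Here $J$ is entire and bounded on vertical strips, and
$$A'(x)=e^{-su_\tau(x)}\int_0^{\tau(x)}e^{st}A(x,t)\,dt,\qquad B'(x)=e^{su_\tau(x)}\int_0^{\tau(x)}e^{-st}B(x,t)\,dt .$$

Take $\theta$ so close to $1$ that $A',B'$ have norms $O(1+|s|)$ in $\mathcal F_{\theta^3}$ for $|\operatorname{Re}s|\le1$. Telescoping their values at the points $x_v$, write $A'=\sum_{j\ge0}A'_j$ and $B'=\sum_{j\ge0}B'_j$. The $j$-th terms are constant on $j$-cylinders, entire in $s$, and $O((1+|s|)\theta^{3j})$.

The function $h_s=\sum_jL_f^j(A'_j\circ\sigma^j)$ has norm $O(1+|s|)$ in $\mathcal F_\theta^+$. It satisfies $\int A'G\,d\mu=\int h_sG\,d\mu$ for every bounded $G$ depending only on the future coordinates. Hence the terms of $\hat\rho$ containing $B'_j$ with $N\ge j$ add up to
$$\frac1{\mu(\tau)}\int\big[(1-L_{f-s\tau^+})^{-1}h_s\big]\,e^{-sS_j\tau^+}\,B'_j\circ\sigma^j\,d\mu .$$
For small $|\operatorname{Re}s|$ these expressions are summable over $j$ wherever the resolvent exists, and so are the terms with $N<j$.

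Near the imaginary axis the operators $L_{f-s\tau^+}$ have essential spectral radius less than $1$. So $\hat\rho$ extends meromorphically to a strip about that axis. By (1.1) it is holomorphic and polynomially bounded there for large $|\operatorname{Im}s|$.

The operator $L_{f-ib\tau^+}$ has spectral radius $1$ exactly when $b\tau^+$ is cohomologous to a constant modulo $2\pi$ (see [PP]). For $b\ne0$ this would hold for all integer multiples of $b$, contrary to (1.1). There is no pole at $0$ either, since $s\hat\rho(s)\to0$ as $s\downarrow0$ by ergodicity. Thus $\hat\rho$ is holomorphic and polynomially bounded in some strip $|\operatorname{Re}s|\le a_1$.

Extend $\rho$ by zero to $t<0$, and let $\rho_\eta$ be its convolution with a smooth bump of mass one rescaled to $[0,\eta]$, $\eta\le1$. Shifting the contour in the inversion formula gives $|\rho_\eta(t)|\le C\eta^{-q}e^{-a_1t}$ for some $q$. Also $|\rho(t)-\rho_\eta(t)|\le C\eta^\alpha$ for $t\ge1$. It remains to take $\eta=e^{-a_1t/(2q)}$. ∎

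## References

[AW] R. Adler and B. Weiss, *Similarity of automorphisms of the torus*, Mem. Amer. Math. Soc. **98** (1970).

[B] R. Bowen, *Equilibrium states and the ergodic theory of Anosov diffeomorphisms*, Lecture Notes in Math. **470**, Springer, 1975.

[BR] R. Bowen and D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. **29** (1975), 181–202.

[D1] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. **147** (1998), 357–390.

[D2] D. Dolgopyat, *Prevalence of rapid mixing in hyperbolic flows*, Ergodic Theory Dynam. Systems **18** (1998), 1097–1114.

[D3] D. Dolgopyat, *Prevalence of rapid mixing II: topological prevalence*, Ergodic Theory Dynam. Systems **20** (2000), 1045–1059.

[F] M. Field, *Exponential mixing for smooth hyperbolic suspension flows*, Regul. Chaotic Dyn. **16** (2011).

[FMT] M. Field, I. Melbourne and A. Török, *Stability of mixing and rapid mixing for hyperbolic flows*, Ann. of Math. **166** (2007), 269–291.

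[G] L. Gossart, *Flat traces for a random partially expanding map*, Ann. Henri Poincaré **21** (2020).

[L] C. Liverani, *On contact Anosov flows*, Ann. of Math. **159** (2004), 1275–1312.

[M] C. McDiarmid, *On the method of bounded differences*, Surveys in Combinatorics, London Math. Soc. Lecture Note Ser. **141** (1989), 148–188.

[PP] W. Parry and M. Pollicott, *Zeta functions and the periodic orbit structure of hyperbolic dynamics*, Astérisque **187–188** (1990).

[P] M. Pollicott, *On the rate of mixing of Axiom A flows*, Invent. Math. **81** (1985), 413–426.

[R] D. Ruelle, *Flots qui ne mélangent pas exponentiellement*, C. R. Acad. Sci. Paris **296** (1983), 191–193.

[S1] L. Stoyanov, *Spectra of Ruelle transfer operators for Axiom A flows*, Nonlinearity **24** (2011), 1089–1120.

[S2] L. Stoyanov, *Spectral properties of Ruelle transfer operators for regular Gibbs measures and decay of correlations for contact Anosov flows*, Mem. Amer. Math. Soc. **283** (2023).

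[TZ] M. Tsujii and Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. **197** (2023), 65–158.

[W] W. Wu, *Exponential mixing of frame flows in negative curvature*, arXiv:2612.32366 (2026).
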